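# Almost sure diffusion and Gaussian speckle for the lattice Schrödinger equation with a fluctuating potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a quantum particle on $\mathbb Z^d$ in an arbitrary bounded static potential, perturbed by Markov noise of fixed strength. We prove that the mean density satisfies the Gaussian upper bound, near-diagonal lower bound and Hölder estimate of a uniformly parabolic equation. For almost every realization of the noise, the unaveraged density has the same diffusive profile as the mean. The wave function itself is asymptotically complex Gaussian white noise multiplied by the square root of that profile. For ergodic static potentials we prove a local central limit theorem and determine the order of the diffusion constant at weak noise. This proves Schenker's almost sure diffusion conjecture, and the conjectures of Schenker, Tilocco and Zhang on diffusive bounds for arbitrary potentials and on the almost Mathieu operator.

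## 1. Introduction

Consider on $\ell^2(\mathbb Z^d)$, $d\ge1$, the equation
$$i\partial_t\psi_t(x)=(H\psi_t)(x)+\lambda\,v(\omega_x(t))\,\psi_t(x),\qquad H=\Delta+u. \tag{1}$$
Here $\Delta\psi(x)=\sum_{|y-x|=1}\psi(y)$, the potential $u$ is bounded and real, and $\lambda>0$.

The processes $\omega_x$ are independent copies of a stationary reversible Markov process with right-continuous paths in a Polish space. Its invariant law is $\pi$ and its generator is $-b$. We assume a spectral gap: $b\ge c>0$ on mean-zero functions in $L^2(\pi)$. The function $v$ is bounded, real, of mean zero, and nonzero in $L^2(\pi)$. (A nonzero mean would only change a global phase.) This includes the flip process of [STZ] and the periodic Brownian motions of [S], the models for which the conjectures below were stated.

Let $U_{t,s}$ be the propagator of (1), let $U_t=U_{t,0}$, and set
$$p_t(x)=\mathbb E|U_t(x,0)|^2 .$$
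The expectation is over the noise only.

### 1.1 Previous results

Pillet [P] found a Feynman–Kac formula for the mean density matrix. For arbitrary bounded $u$, Tcheremchantsev [T] proved diffusive bounds on mean position moments up to logarithmic factors. Exact diffusive scaling and a central limit theorem for the mean density are known in three cases:

- $u=0$, by Kang–Schenker [KS], with higher moments by Musselman–Schenker [MS];
- i.i.d. and similar random $u$, averaged also over $u$, by Schenker [S], who proved that the diffusion constant is of order $\lambda^2$ under localization;
- periodic $u$, by Schenker–Tilocco–Zhang [STZ], with diffusion constant of order $\lambda^{-2}$.

These papers also allow more general hopping and spatially correlated noise. They pose the following problems, which to my knowledge have remained open.

- Diffusion holds almost surely, without averaging [S, Conjecture 1.3].
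- For every bounded $u$, the upper and lower diffusion constants are positive and finite. They are of order $\lambda^{-2}$ if $H$ is ballistic and of order $\lambda^2$ if $H$ is localized [STZ, Conjecture 1.3].
- For the almost Mathieu operator, the diffusion constant exists, is smooth in the parameters, and has these two orders in the two phases [STZ, Conjecture 1.5].

A finer prediction is that a wave which has travelled far through a random medium becomes a complex Gaussian field, or *speckle*. Results of this kind are known for continuum models in weak-coupling limits, by Bal–Komorowski–Ryzhik [BKR], Gu–Komorowski [GK] and Bal–Nair [BN]. Here the coupling is fixed and $t\to\infty$.

### 1.2 New results

Theorems 1–3 hold for **every** bounded $u$ and every $\lambda>0$.

**Theorem 1 (mean density).** There are $C,c,\beta>0$ such that for $t\ge1$,
$$p_t(x)\le Ct^{-d/2}e^{-c|x|^2/(t+|x|)},\qquad |p_t(x)-p_t(y)|\le Ct^{-d/2}\big(|x-y|/\sqrt t\big)^\beta .$$
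For each $L$ there are $c_L,t_L>0$ with $p_t(x)\ge c_Lt^{-d/2}$ whenever $|x|\le L\sqrt t$ and $t\ge t_L$. In particular, $\sum_x|x|^qp_t(x)\asymp t^{q/2}$ as $t\to\infty$, for every $q>0$.

**Theorem 2 (almost sure diffusion).** With probability one the following holds. For every normalized $\psi_0\in\ell^2$ and every bounded continuous $f$,
$$\lim_{t\to\infty}\sum_xf(x/\sqrt t)\big(|\psi_t(x)|^2-p_t(x)\big)=0. \tag{2}$$
If $\psi_0$ has finite support, then (2) holds for all continuous $f$ of polynomial growth, and
$$\sum_x|x|^2|\psi_t(x)|^2\asymp t,\qquad \|\psi_t\|_\infty=t^{-d/4+o(1)}.$$

**Theorem 3 (Gaussian speckle).** Let $(Z_x)$ be independent standard complex Gaussians. If $\psi_0$ is normalized and finitely supported, then for all $N,N'\ge0$ there is $\gamma>0$ such that, uniformly in the points $x_i,y_j$,
$$\mathbb E\prod_{i=1}^N\psi_t(x_i)\prod_{j=1}^{N'}\overline{\psi_t(y_j)}
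=\mathbb E\prod_{i=1}^N\sqrt{p_t(x_i)}\,Z_{x_i}\prod_{j=1}^{N'}\sqrt{p_t(y_j)}\,\overline{Z_{y_j}}+O\big(t^{-(N+N')d/4-\gamma}\big). \tag{3}$$
For every normalized $\psi_0\in\ell^2$ and distinct points $x_1(t),\dots,x_k(t)=O(\sqrt t)$, the variables $\psi_t(x_i)/\sqrt{p_t(x_i)}$ converge jointly in law to independent standard complex Gaussians.

Next let $(T_x)$ be an ergodic measure-preserving action of $\mathbb Z^d$ on a probability space $(\Theta,\nu)$. Let $u_\theta(x)=\mathsf u(T_x\theta)$, with $\mathsf u$ bounded, real and measurable, and let $H_\theta=\Delta+u_\theta$. For $\eta>0$ and $e\in\mathbb R^d$, define from the *noiseless* dynamics
$$\sigma_e(\eta)=\inf_{f\in L^\infty(\nu)}\int d\nu\int_0^\infty\eta e^{-\eta t}\sum_x|e^{-itH_\theta}(x,0)|^2\,\big|e\cdot x+f(T_x\theta)-f(\theta)\big|^2dt .$$
Let $\mathsf m(\eta)$ be the same integral, without the infimum and with $|x|^2$ as the last factor. It is the averaged second moment at time scale $1/\eta$.

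**Theorem 4 (ergodic potentials).** There is a positive definite matrix $\mathbf D$ such that for $\nu$-a.e. $\theta$,
$$\lim_{t\to\infty}\sup_x\big|t^{d/2}p_t(x)-\Phi_{\mathbf D}(x/\sqrt t)\big|=0, \tag{4}$$
where $\Phi_{\mathbf D}$ is the centered Gaussian density with covariance $\mathbf D$. For the potentials $gu_\theta$, the matrix $\mathbf D$ is real analytic in $(g,\lambda)\in\mathbb R\times(0,\infty)$. Uniformly in $e$ and $0<\lambda\le1$,
$$e\cdot\mathbf De\asymp\lambda^2\sigma_e(\lambda^2). \tag{5}$$

**Corollary 5.** Put $D=\operatorname{tr}\mathbf D$.

1. For a.e. $\theta$, almost surely in the noise, $\sum_xf(x/\sqrt t)|\psi_t(x)|^2\to\int f\,\Phi_{\mathbf D}$ for all $f,\psi_0$ as in Theorem 2.
2. For $0<\lambda\le1$, we have $c\lambda^2\le D\le C\lambda^2\mathsf m(\lambda^2)$. In particular $D\asymp\lambda^2$ if $\mathsf m$ is bounded. If $\limsup_{\eta\to0}\eta^2\mathsf m(\eta)>0$, then $D\asymp\lambda^{-2}$.
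3. Let $d=1$ and $u(x)=2g\cos2\pi(\theta+\alpha x)$ with $\alpha$ irrational. Then (4) holds for every $\theta$, and $D(g,\lambda)$ is real analytic. As $\lambda\to0$, $D\asymp\lambda^{-2}$ if $|g|<1$, and $D\asymp\lambda^2$ if $|g|>1$ and $\alpha$ is Diophantine.

Thus [S, Conjecture 1.3], [STZ, Conjecture 1.5] and the first assertion of [STZ, Conjecture 1.3] hold. We prove the small-$\lambda$ assertions of the last conjecture only for ergodic potentials, with the averaged hypotheses in part 2. The remark at the end of Section 5 shows that some such restriction is needed.

**Method.** Moments of $\psi_t$ are entries of the mean density matrix of $N$ bosons driven by the same noise. We develop a De Giorgi–Nash theory for this evolution, using no translation invariance (Sections 2 and 3). A Schatten-norm variance estimate then gives self-averaging and factorizes the moments (Section 4).

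**Conventions.** Positive constants $C,c,\beta,\gamma$ may change from line to line. They may depend on $d$, $\lambda$, the noise, a bound for $\|u\|_\infty$, and fixed data such as $N$ and $\psi_0$. In (5), Corollary 5 and their proofs, the comparison constants do not depend on $\lambda$. Functions are identified with diagonal matrices. Inner products are linear in the second argument. "Negligible" means decaying faster than every power of time.

## 2. A coercive energy

### 2.1 The $N$-boson semigroup

Fix $N\ge1$ and put $n=Nd$. Let $\mathbb X=\mathbb X_N$ be the quotient of the graph $(\mathbb Z^d)^N=\mathbb Z^n$ by permutations of the $N$ points, with graph distance $\rho$. A configuration $\xi=[x_1,\dots,x_N]$ has occupation numbers $\xi_z$, and we write $\xi!=\prod_z\xi_z!$.

The fibres of the quotient map have at most $N!$ points. Hence balls of radius $R\ge1$ have $\asymp R^n$ points, and the Nash inequality on $\mathbb Z^n$ gives
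$$\|f\|_2^{2+4/n}\le C\|\nabla f\|_2^2\,\|f\|_1^{4/n}\quad\text{on }\mathbb X. \tag{6}$$

Identify $\ell^2(\mathbb X)$ with the symmetric tensors, so that
$$\psi^{\otimes N}(\xi)=\sqrt{N!/\xi!}\ \prod_i\psi(x_i). \tag{7}$$
The restriction of $U_t^{\otimes N}$, again written $U_t$, has Hamiltonian $H_N+\lambda V$ with $V(\xi)=\sum_z\xi_zv(\omega_z)$. The off-diagonal entries of $H_N$ vanish except on edges of $\mathbb X$. If $\eta$ arises from $\xi$ by moving a particle from $x$ to a neighbour $y$, the entry is $\sqrt{\xi_x\eta_y}\in[1,N]$.

Let $\Omega$ be the space of noise configurations with the measure $\pi^{\otimes\mathbb Z^d}$. Let $\mathcal H=L^2(\Omega\times\mathbb X\times\mathbb X)$, the space of random Hilbert–Schmidt matrices. Define
$$AF=i[H_N,F],\quad WF=i\lambda[V,F],\quad B=\sum_zb_z,\quad \mathcal L=A+W+B,\quad P_t=e^{-t\mathcal L}.$$
Pillet's formula [P] reads
$$P_tF(\omega)=\mathbb E[U_tF(\omega(0))U_t^*\mid\omega(t)=\omega],\qquad P_t^*F(\omega)=\mathbb E[U_t^*F(\omega(t))U_t\mid\omega(0)=\omega]. \tag{8}$$
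Indeed, by the Markov property the Dyson expansions in the bounded operator $A+W$ agree term by term.

The adjoint $\mathcal L^*=-A-W+B$ is obtained by changing the signs of $H$ and $v$. These signs play no role in Sections 2 and 3, so every estimate there has an adjoint version.

Decompose $\mathcal H=\mathcal H_0\oplus\mathcal H_1\oplus\mathcal H_2$ into nonrandom diagonal matrices, nonrandom matrices with zero diagonal, and matrices of mean zero. Call the projections $\Pi,\Pi_1,\Pi_2$, and put $Q=1-\Pi$. Then:

- **(S1)** $A$ and $W$ are bounded and skew-adjoint, $A$ commutes with $\Pi_2$, and $\Pi A\Pi=0$.
- **(S2)** $B$ is self-adjoint, vanishes on $\mathcal H_0\oplus\mathcal H_1$, and satisfies $B\ge c$ on $\mathcal H_2$.
- **(S3)** $W\Pi=0$, $W\mathcal H_1\subset\mathcal H_2$, and $\|B^{-1/2}Wo\|\ge c\lambda\|o\|$ for $o\in\mathcal H_1$, with $c$ independent of $\lambda$.

(S2) is tensorization of the spectral gap. The inequality in (S3) follows from
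$$\|B^{-1/2}(V(\xi)-V(\eta))\|_{L^2(\Omega)}^2=\langle v,b^{-1}v\rangle\sum_z(\xi_z-\eta_z)^2 .$$
This is why we use symmetric tensors: the noise distinguishes any two points of $\mathbb X$.

For $F=f+o+r$ in this decomposition, define
$$\mathcal E(F)=\|Af\|^2+\|o\|^2+\|B^{1/2}r\|^2 .$$
Note that $\|Af\|\asymp\|\nabla f\|_2$ and $\|QF\|^2\le C\mathcal E(F)$.

### 2.2 Coercivity

The next lemma is a three-level version of the hypocoercivity method of [DMS]. It uses only (S1)–(S3).

**Lemma 6.** There is a self-adjoint operator $M$ with $\frac12\le M\le\frac32$ and $\Pi M\Pi=\Pi$ such that
$$\|(M-1)F\|^2+\mathcal E((M-1)F)\le\tfrac14\mathcal E(F),\qquad \langle MF,F\rangle\ge\|\Pi F\|^2-\mathcal E(F), \tag{9}$$
and, for $F\in\operatorname{Dom}B$ and $G\in\operatorname{Dom}B^{1/2}$,
$$\operatorname{Re}\langle MF,\mathcal LF\rangle\ge c\,\mathcal E(F),\qquad|\langle G,\mathcal LF\rangle|^2\le C\mathcal E(G)\mathcal E(F). \tag{10}$$

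*Proof.* The three components of $\mathcal LF$ are
$$\Pi Ao,\qquad Af+\Pi_1Ao+\Pi_1Wr,\qquad Wo+(A+\Pi_2W+B)r .$$
Since $\langle G,\Pi Ao\rangle=-\langle A\Pi G,o\rangle$, the second bound in (10) follows.

Put $T=B^{-1}W\Pi_1$ and $M=1+\varepsilon^2(T+T^*)+\varepsilon^3(A\Pi-\Pi A)$. Then
$$MF=F+\varepsilon^2(To+T^*r)+\varepsilon^3(Af-\Pi Ao),$$
$$\langle MF,F\rangle=\|F\|^2+2\varepsilon^2\operatorname{Re}\langle To,r\rangle+2\varepsilon^3\operatorname{Re}\langle Af,o\rangle .$$
For small $\varepsilon$ this gives (9) and the other stated properties of $M$.

Write $X=\|Af\|$, $Y=\|o\|$ and $Z=\|B^{1/2}r\|$. By (S3), $\langle To,Wo\rangle\ge cY^2$. Therefore
$$\operatorname{Re}\langle MF,\mathcal LF\rangle\ge Z^2+c\varepsilon^2Y^2+\varepsilon^3X^2-C\varepsilon^2Z(X+Y+Z)-C\varepsilon^3(XY+XZ+Y^2).$$
Each negative term is at most $C\varepsilon^{1/2}(Z^2+\varepsilon^2Y^2+\varepsilon^3X^2)$. Fix $\varepsilon$ small. ∎

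Differentiating $\langle MP_tF,P_tF\rangle$ gives the first bound in
$$\int_0^\infty\mathcal E(P_tF)\,dt\le C\|F\|^2,\qquad \mathcal E(P_tF)\le\frac Ct\|F\|^2. \tag{11}$$
For the second, (9) and (10) show that in the inner product $\langle M\cdot,\cdot\rangle$ the numerical range of $\mathcal L$ lies in a sector with vertex $0$ and half-angle less than $\pi/2$. Also $1+\mathcal L$ is onto. So $P_t$ is a bounded analytic semigroup and $\|\mathcal LP_t\|\le C/t$. Now apply (10).

**Lemma 7 (weights, after Davies [Da]).** Let $\phi:\mathbb X\to\mathbb R$ be $a$-Lipschitz with $a\le1$. Let $m$ multiply the $(\xi,\eta)$ entry of a matrix by $e^{(\phi(\xi)+\phi(\eta))/2}$. For nonrandom finitely supported $F$, the function $y(t)=\langle MmP_tF,mP_tF\rangle$ satisfies
$$y'\le-c\,\mathcal E(mP_tF)+Ca^2y. \tag{12}$$

*Proof.* The weight commutes with $W$, $B$ and the three projections. Hence $m\mathcal Lm^{-1}=\mathcal L+A'$, where $A'=mAm^{-1}-A$ satisfies $\|A'\|\le Ca$ and $\Pi A'\Pi=0$. Thus $G=mP_tF$ equals $e^{-t(\mathcal L+A')}mF$. For unbounded $\phi$, this identity follows by truncating $\phi$, since the corresponding operators $A'$ converge strongly.

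Both $G$ and $MG$ lie within $C\mathcal E(G)^{1/2}$ of $\Pi G$. Since $\Pi A'\Pi=0$, we get $|\langle MG,A'G\rangle|\le Ca\|G\|\mathcal E(G)^{1/2}$. Combine this with (10). ∎

## 3. Heat kernel estimates

Let $E_{\xi\xi'}$ denote the matrix units. Set
$$k_t(\eta,\eta';\xi,\xi')=\langle E_{\eta\eta'},P_tE_{\xi\xi'}\rangle=\mathbb E\,U_t(\eta,\xi)\overline{U_t(\eta',\xi')},\qquad K_t(\eta,\xi)=\mathbb E|U_t(\eta,\xi)|^2 .$$
The matrix $K_t$ is doubly stochastic and represents $\Pi P_t\Pi$. It is not a semigroup.

### 3.1 Upper bounds

**Proposition 8.** If $F$ is nonrandom, of rank one and of norm one, then
$$\|P_tF\|\le C(1+t)^{-n/4},\qquad\|QP_tF\|\le Ct^{-n/4-1/2}. \tag{13}$$
If $m_a$ is the weight for $\phi=a\rho(\cdot,\xi)$, with $0\le a\le1$, then
$$\|m_aP_tE_{\xi\xi}\|\le C(1+t)^{-n/4}e^{Ca^2t}. \tag{14}$$
Consequently, with $\rho=\rho(\xi,\eta)$,
$$K_t(\eta,\xi)\le C(1+t)^{-n/2}e^{-c\rho^2/(t+\rho)}. \tag{15}$$

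*Proof.* We use Nash's argument [N], which was combined with hypocoercivity in [B+]. Unitarity and Cauchy–Schwarz give $\|\Pi P_tF\|_{\ell^1}\le1$. Also $\|P_tF\|\le1$. By (6),
$$\|P_tF\|^{2+4/n}\le C\mathcal E(P_tF).$$
So $y=\langle MP_tF,P_tF\rangle$ satisfies $y'\le-cy^{1+2/n}$. This proves the first bound in (13). The second follows by applying (11) on $[t/2,t]$.

For $t\ge1$ put $h(t)=t^{n/4}\|m_{1/\sqrt t}P_tE_{\xi\xi}\|$. By (12), $h$ is bounded on $[1,4]$. The inequality $\|m_{a/2}G\|^2\le\|G\|\,\|m_aG\|$, together with (13) and (12), gives $h(4t)^2\le Ch(t)$. Hence $h$ is bounded.

This proves (14) for $t\ge1$ and $a\le t^{-1/2}$. For larger $a$, apply (12) from time $a^{-2}$ to time $t$, and use $a^{n/2}\le Ct^{-n/4}e^{a^2t}$. For $t\le1$ use (12) directly.

Finally, $K_t(\eta,\xi)=\langle P_{t/2}^*E_{\eta\eta},P_{t/2}E_{\xi\xi}\rangle$. The product of the weights centered at $\xi$ and $\eta$ is at least $e^{a\rho}$. So $K_t(\eta,\xi)\le C(1+t)^{-n/2}e^{Ca^2t-a\rho}$. Optimize in $a$. ∎

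Insert $1=\Pi+Q$ between $P_t$ and $P_s$. By (11) and (13), this gives two approximate semigroup laws:
$$\|K_{t+s}-K_tK_s\|_{\ell^2\to\ell^2}\le Cs^{-1/2}, \tag{16}$$
$$k_{t+s}(\eta,\eta';\xi,\xi')=\sum_\zeta k_t(\eta,\eta';\zeta,\zeta)\,k_s(\zeta,\zeta;\xi,\xi')+O\big((st)^{-n/4-1/2}\big). \tag{17}$$

### 3.2 The lower bound

The classical proofs apply logarithms or truncations to a solution, which is awkward for matrices. Instead we restart the evolution a bounded number of times from level sets of its diagonal part. An isoperimetric estimate in the spirit of De Giorgi and Modica–Mortola shows that these sets grow.

**Lemma 9.** For every $L\ge1$ there are $c_L,R_L>0$ with the following property. Let $R\ge R_L$, and let $S,S'$ be subsets of one ball of radius $LR$, each with at least $R^n/L$ points. Then $\langle1_{S'},K_{R^2}1_S\rangle\ge c_LR^n$.

*Proof.* Let $\xi_0$ be the center of the ball. Put $w=e^{-\rho(\cdot,\xi_0)/R}$ and $\mu=w/\sum w$. Then $\sum w\asymp R^n$, and $\mu(S),\mu(S')\ge\delta$ for some $\delta=\delta(L)\in(0,\frac12]$. Write
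$$\mu(|\nabla h|^p)=\sum_\xi\mu(\xi)\sum_{\eta\sim\xi}|h(\eta)-h(\xi)|^p .$$

*Step 1: a Poincaré inequality.* For bounded $\varphi$,
$$\mu(|\varphi-\mu(\varphi)|)\le CR\,\mu(|\nabla\varphi|). \tag{18}$$
For the weight $e^{-|x|/R}$ on $\mathbb Z$, this follows by telescoping $\varphi(x)-\varphi(0)$. It extends to the product weight on $\mathbb Z^n$ by averaging one coordinate at a time. The product weight centered at a lift of $\xi_0$ has push-forward between $w$ and $N!\,w$, which gives (18).

*Step 2: an energy inequality.* Let $\varepsilon$ be small and $s=\varepsilon^2R^2$, with $R$ large in terms of $\varepsilon$. We claim that for each $f:\mathbb X\to[0,1]$ there is $\tau\in I=[\varepsilon^2s,\,2s\log(1/\varepsilon)]$ such that $h=K_\tau f$ satisfies
$$\mu(h^2)+cs\,\mu(|\nabla h|^2)\le\mu(f^2)+C\varepsilon^2. \tag{19}$$
Here $c,C$ do not depend on $\varepsilon$ or $R$.

First let $f$ have finite support. Apply Lemma 7 with $e^\phi=\sqrt w$, and write $G_\tau=mP_\tau f$. Then $y(0)=\sum wf^2$, because $\Pi M\Pi=\Pi$. Multiply (12) by $e^{-\tau/s}$ and integrate by parts:
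$$\int_0^\infty\big[y(\tau)+cs\,\mathcal E(G_\tau)\big]e^{-\tau/s}\frac{d\tau}s\le(1+C\varepsilon^2)\sum wf^2 .$$
By (9), for large $s$ we may replace $y(\tau)$ by $\|\Pi G_\tau\|^2=\sum w(K_\tau f)^2$, at the cost of halving $c$. Since $0\le K_\tau f\le1$,
$$\mathcal E(G_\tau)\ge c\|\nabla(\sqrt w\,K_\tau f)\|_2^2\ge\big(c\,\mu(|\nabla K_\tau f|^2)-CR^{-2}\big)\sum w .$$
Thus (19) holds on average over $e^{-\tau/s}d\tau/s$. Fatou's lemma extends this to all $f:\mathbb X\to[0,1]$. The interval $I$ has probability at least $1-2\varepsilon^2$, and the left side of (19) is nonnegative. The claim follows.

*Step 3: growth of level sets.* Put $S_0=S$. Given $S_j$, choose $\tau_j$ and $h=K_{\tau_j}1_{S_j^c}$ as in Step 2. Define
$$S_{j+1}=\{h\le1-\varepsilon^2\}=\{K_{\tau_j}1_{S_j}\ge\varepsilon^2\},\qquad a_j=\mu(S_j^c),\qquad\varphi=\min(h,1-\varepsilon^2)^2 .$$
On an edge with $h(\xi)\le h(\eta)$ we have, since $s\ge1$,
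$$\sqrt s\,|\varphi(\eta)-\varphi(\xi)|\le1_{S_{j+1}}(\xi)\,h(\xi)^2+2s\,|h(\eta)-h(\xi)|^2 .$$
Sum over edges and use (18), then (19). Since $h>1-\varepsilon^2$ outside $S_{j+1}$, we obtain
$$c\varepsilon\,\mu(|\varphi-\mu(\varphi)|)\le a_j-a_{j+1}+C\varepsilon^2 .$$

Suppose $a_j\le1-\delta$. Then $\mu(\varphi)\le1-\delta+C\varepsilon^2$ by (19), while $\varphi=(1-\varepsilon^2)^2$ on $S_{j+1}^c$. For small $\varepsilon$ this gives $\mu(|\varphi-\mu(\varphi)|)\ge\delta a_{j+1}/2$. Hence
$$(1+c\delta\varepsilon)\,a_{j+1}\le a_j+C\varepsilon^2 .$$
If $\varepsilon$ is small in terms of $\delta$, it follows that $a_{j+1}\le1-\delta$, so the argument iterates. After $k=\lceil\varepsilon^{-3/2}\rceil$ steps,
$$a_k\le(1+c\delta\varepsilon)^{-k}+C\varepsilon/\delta,\qquad\sum_{j<k}\tau_j\le2k\varepsilon^2\log(1/\varepsilon)R^2\le R^2 .$$
The bound on $a_k$ tends to zero with $\varepsilon$.

*Step 4: conclusion.* Let $\tau_*=R^2-\sum_{j<k}\tau_j$. By (12) and monotone convergence, $\mu((K_{\tau_*}1_{S_k^c})^2)\le Ca_k$. We may therefore fix $\varepsilon=\varepsilon(\delta)$ so that $\mu(1_{S'}K_{\tau_*}1_{S_k})\ge\delta/2$. Positivity gives
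$$\langle1_{S'},K_{\tau_*}K_{\tau_{k-1}}\cdots K_{\tau_0}1_S\rangle\ge c\delta\varepsilon^{2k}R^n .$$
By (16), the product differs from $K_{R^2}$ by at most $Ck/(\varepsilon^2R)$ in operator norm. Since $|S|,|S'|\le C(LR)^n$, the lemma follows for large $R$. ∎

**Proposition 10.** For every $L$, we have $K_t(\eta,\xi)\ge c_Lt^{-n/2}$ whenever $\rho(\xi,\eta)\le L\sqrt t$ and $t\ge t_L$.

*Proof.* Write $t=3R^2$. By (15), the probability vector $K_{R^2}(\cdot,\xi)$ is at most $CR^{-n}$ and has mass at least $\frac12$ within distance $CR$ of $\xi$. So it is at least $cR^{-n}$ on a set $S$ of at least $cR^n$ points in that ball. Choose $S'$ in the same way for $K_{R^2}(\eta,\cdot)$.

Lemma 9 gives $(K_{R^2})^3(\eta,\xi)\ge c_LR^{-n}$. On the other hand,
$$K_t(\eta,\xi)=\langle P_{R^2}^*E_{\eta\eta},\,P_{R^2}P_{R^2}E_{\xi\xi}\rangle .$$
Inserting $\Pi$ on both sides of the middle factor turns this into $(K_{R^2})^3(\eta,\xi)$. By (13), the error is $O(R^{-n-1})$. ∎

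### 3.3 Hölder continuity and decoherence

**Proposition 11.** There is $\beta>0$ such that for $t\ge1$,
$$|K_t(\eta,\xi)-K_t(\eta',\xi')|\le Ct^{-n/2}\left(\frac{\rho(\xi,\xi')+\rho(\eta,\eta')}{\sqrt t}\right)^{\beta}. \tag{20}$$

*Proof.* By the adjoint symmetry we may take $\eta=\eta'$. Let $r=\rho(\xi,\xi')\ge1$ and $h_t=K_t(\cdot,\xi)-K_t(\cdot,\xi')$, so that $\sum h_t=0$. We use a weighted norm, as in the proof of Harris's theorem in [HM]. For $t_0\in[r^2,4r^2)$ and $t_j=4^jt_0$, set
$$a_j=\|h_{t_j}\|_1,\qquad b_j=t_j^{-1/2}\sum_\zeta\rho(\zeta,\xi)\,|h_{t_j}(\zeta)| .$$
Both are bounded, by (15).

Let $t=t_j$. The error $h_{4t}-K_{3t}h_t$ is $O(t^{-n/2-1})$ by (17). It is also $O(t^{-n/2}e^{-c\rho(\cdot,\xi)/\sqrt t})$ by (15). Taking the geometric mean of these bounds, it contributes $O(t^{-1/2})=O(2^{-j})$ to $a_{j+1}$ and $b_{j+1}$. The kernel $K_{3t}$ moves mass a mean distance at most $C\sqrt t$, so
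$$b_{j+1}\le\tfrac12b_j+C_1a_j+C2^{-j}.$$

Let $L=16C_1$, and let $\Lambda$ be the ball of radius $L\sqrt t$ about $\xi$. For $j$ larger than a constant, Proposition 10 shows that the columns $K_{3t}(\cdot,\zeta)$, $\zeta\in\Lambda$, dominate a common measure of fixed mass $\kappa>0$. Subtract this measure from those columns, and use $|\sum_\Lambda h_t|\le\sum_{\Lambda^c}|h_t|\le b_j/L$. This gives
$$a_{j+1}\le(1-\kappa)a_j+2\kappa b_j/L+C2^{-j}.$$
Therefore $z_j=a_j+\kappa b_j/(2C_1)$ satisfies
$$z_{j+1}\le\max(1-\kappa/2,\,3/4)\,z_j+C2^{-j}.$$
It follows that $\|h_t\|_1\le C(r/\sqrt t)^\beta$ for all $t\ge1$, with some $\beta\in(0,1]$. Finally, (17) and (15) give $\|h_{2t}\|_\infty\le Ct^{-n/2}(\|h_t\|_1+t^{-1})$. ∎

For $N=1$, Propositions 8, 10 and 11 prove **Theorem 1**.

**Proposition 12.** Let $\psi_0$ be normalized and finitely supported, and put $\Psi_t=\psi_t^{\otimes N}$. Uniformly in $\eta,\eta'$, and in $\xi$ with all particles in $\{|x|\le t^{1/3}\}$,
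$$\mathbb E\,\Psi_t(\eta)\overline{\Psi_t(\eta')}=1_{\eta=\eta'}K_t(\eta,\xi)+O(t^{-n/2-\gamma}), \tag{21}$$
$$\sum_\eta\big|\,\mathbb E|\Psi_t(\eta)|^2-K_t(\eta,\xi)\big|\le Ct^{-\gamma}. \tag{22}$$

*Proof.* We first show that $k_t(\eta,\eta';\xi,\xi')=O(t^{-n/2-\gamma})$, uniformly in all four configurations, unless $\xi=\xi'$ and $\eta=\eta'$.

Let $\xi\ne\xi'$, $s=\frac12t^{1-1/(n+2)}$ and $h(\zeta)=k_s(\zeta,\zeta;\xi,\xi')$. Unitarity gives $\sum h=0$. Also $|h(\zeta)|^2\le K_s(\zeta,\xi)K_s(\zeta,\xi')$, so Cauchy–Schwarz and (15) give $\sum_\zeta\rho(\zeta,\xi)^\beta|h(\zeta)|\le Cs^{\beta/2}$. By (17) and (20),
$$k_t(\eta,\eta;\xi,\xi')=\sum_\zeta\big(K_{t-s}(\eta,\zeta)-K_{t-s}(\eta,\xi)\big)h(\zeta)+O(t^{-n/2-3/4})=O(t^{-n/2-\gamma}).$$
The case $\xi=\xi'$, $\eta\ne\eta'$ is the adjoint statement. If both pairs are distinct, apply (17) at time $t/2$ and use $\sum_\zeta|k_{t/2}(\eta,\eta';\zeta,\zeta)|\le1$.

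Now expand $\Psi_0$ in its finitely many basis vectors. Apply the bound just proved to the off-diagonal terms and (20) to the diagonal ones. This gives (21). To get (22), sum (21) over the ball of radius $\sqrt t\log^2t$ about $\xi$. The rest of the sum is negligible by (15). ∎

## 4. A single realization of the noise

### 4.1 A variance bound

In the next lemma $N=1$, and $\|\cdot\|_p$ is the norm of the Schatten class $\mathcal S_p$. The key point is that the noise at one site acts through a commutator of rank at most two.

**Lemma 13.** Let $2<q<\infty$, and let $f,g$ be real and finitely supported. For $t\ge1$,
$$\operatorname{Var}\operatorname{Tr}(fU_t^*gU_t)\le C_q\log(2+t)\,\|f\|_q^2\,\|g\|_2^2 .$$

*Proof.* Let $1/p+1/q=1$ and $G_\tau=P_\tau^*g$. For any Hilbert–Schmidt matrix $G$, the commutator $[E_{zz},G]$ has rank at most two. Hence
$$\sum_z\|[E_{zz},G]\|_p^2\le2\sum_z\|[E_{zz},G]\|_2^2=4\sum_{x\ne y}|G(x,y)|^2. \tag{23}$$

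*Step 1: dependence of $G_\tau$ on one site.* Let $\pi_z$ denote averaging over $\omega_z$. The operator $(1-\pi_z)e^{-\tau b_z}$ has norm at most $2$ on $L^2(\Omega;\mathcal S_1)$, and at most $e^{-c\tau}$ on $L^2(\Omega;\mathcal S_2)$. By complex interpolation, its norm on $L^2(\Omega;\mathcal S_p)$ is at most $2e^{-c_p\tau}$.

Let $W_z=i\lambda v(\omega_z)[E_{zz},\cdot\,]$. Then $\mathcal L_z^*=\mathcal L^*+W_z$ is the generator with the fluctuating potential removed at $z$. Its semigroup is the product of $e^{-\tau b_z}$ and a commuting semigroup involving only the other sites. By (8) and Jensen's inequality, the latter contracts $L^2(\Omega;\mathcal S_p)$. Duhamel's formula reads
$$G_\tau=e^{-\tau\mathcal L_z^*}g+\int_0^\tau e^{-(\tau-s)\mathcal L_z^*}W_zG_s\,ds .$$
The first term does not depend on $\omega_z$. By Cauchy–Schwarz, (23) and (11),
$$\sum_z\mathbb E\|(1-\pi_z)G_\tau\|_p^2\le C\int_0^\tau e^{-c_p(\tau-s)}\|QG_s\|^2ds\le\frac{C\|g\|_2^2}{1+\tau}. \tag{24}$$

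*Step 2: a martingale decomposition.* Divide $[0,t]$ into $\lceil t\rceil$ equal intervals with endpoints $s_j$. Let $\mathcal F_j$ be generated by the noise up to time $s_j$. By (8),
$$Y_j:=\mathbb E[\operatorname{Tr}(fU_t^*gU_t)\mid\mathcal F_j]=\operatorname{Tr}\big(f_j\,G_{t-s_j}(\omega(s_j))\big),\qquad f_j=U_{s_j}fU_{s_j}^* .$$
We use the Efron–Stein inequality in the following form. If $Y$ is a square-integrable function of independent variables, and $Y^z$ does not depend on the $z$-th variable, then $\operatorname{Var}Y\le\sum_z\mathbb E|Y-Y^z|^2$. Together with (24), it gives $\operatorname{Var}Y_0\le C\|f\|_q^2\|g\|_2^2$.

Given $\mathcal F_j$, the paths of different sites on $[s_j,s_{j+1}]$ are independent. Write $\tau=t-s_{j+1}$, $G=G_\tau(\omega(s_{j+1}))$ and $U=U_{s_{j+1},s_j}$. Let $U^z$ be the same propagator with the fluctuating potential removed at $z$. Compare
$$Y_{j+1}=\operatorname{Tr}(f_jU^*GU)\quad\text{with}\quad Y^z=\operatorname{Tr}\big(f_jU^{z*}(\pi_zG)U^z\big).$$
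Hölder's inequality and Duhamel's formula give
$$|Y_{j+1}-Y^z|\le\|f\|_q\Big(\|(1-\pi_z)G\|_p+C\int_{s_j}^{s_{j+1}}\|[E_{zz},\tilde G_s]\|_p\,ds\Big),$$
where $\tilde G_s=U_{s_{j+1},s}^*GU_{s_{j+1},s}$. The diagonal matrix $\Pi G_\tau$ commutes with the fluctuating potential, so
$$\|\tilde G_s-\Pi G_\tau\|_2\le\|G-\Pi G_\tau\|_2+\|[H,\Pi G_\tau]\|_2 .$$
Thus the off-diagonal part of $\tilde G_s$ has mean square norm at most $C\mathcal E(G_\tau)$. Since $\tau=0$ or $\tau\ge\frac12$, this is at most $C\|g\|_2^2/(1+\tau)$ by (11). Using (23) and (24),
$$\mathbb E\operatorname{Var}(Y_{j+1}\mid\mathcal F_j)\le C\|f\|_q^2\|g\|_2^2/(1+\tau).$$
Sum over $j$. ∎

**Proposition 14.** Let $\psi_0$ be normalized and finitely supported, and put $X_t(g)=\sum_xg(x)|\psi_t(x)|^2$. Uniformly over $g:\mathbb Z^d\to[-1,1]$,
$$\mathbb E\Big|X_t(g)-\sum_xg(x)p_t(x)\Big|^2\le Ct^{-\gamma}. \tag{25}$$

*Proof.* By (22) with $N=1$, it suffices to bound $\operatorname{Var}X_t(g)$. By (15), we may assume that $g$ is supported in $\{|x|\le t^{3/5}\}$.

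Let $\Lambda=\{|x|\le t^{1/3}\}$ and $T=1_\Lambda U_t^*gU_t1_\Lambda$. We have $X_t(g)^N=\langle\Psi_t,g^{\otimes N}\Psi_t\rangle$. Apply (22) and average over all configurations $\xi$ in $\Lambda$. The average is the normalized trace of $T^{\otimes N}$ on symmetric tensors over $\ell^2(\Lambda)$. For $N=1,2$ this gives
$$\mathbb EX_t(g)=\frac{\mathbb E\operatorname{Tr}T}{|\Lambda|}+O(t^{-\gamma}),\qquad\mathbb EX_t(g)^2=\frac{\mathbb E[(\operatorname{Tr}T)^2+\operatorname{Tr}T^2]}{|\Lambda|(|\Lambda|+1)}+O(t^{-\gamma}).$$
Since $T$ is a contraction,
$$\operatorname{Var}X_t(g)\le|\Lambda|^{-2}\operatorname{Var}\operatorname{Tr}T+O(|\Lambda|^{-1}+t^{-\gamma}).$$
By Lemma 13 with $q=20$, the first term is at most
$$C\log(2+t)\,t^{-2d/3+d/30+3d/5}=C\log(2+t)\,t^{-d/30}.\qquad∎$$

### 4.2 Proof of Theorem 3

Write $[x]=[x_1,\dots,x_N]$. The Gaussian expectation in (3) equals $[x]!\prod_ip_t(x_i)$ if $[x]=[y]$, and is zero otherwise.

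*Case $N\ne N'$.* Use rectangular matrices indexed by $\mathbb X_N\times\mathbb X_{N'}$, with $AF=i(H_NF-FH_{N'})$ and $W$ defined similarly. Here $\mathbb X_0$ is a point, with zero Hamiltonian. Formula (8) holds as before. Configurations of different sizes have different occupation numbers, so (S1)–(S3) hold with $\mathcal H_0=\{0\}$. Then $\mathcal E(F)\ge c\|F\|^2$, and Lemma 6 gives $\|P_t\|\le Ce^{-ct}$. So the moment is exponentially small.

*Case $N=N'$ and $[x]\ne[y]$.* Use (7) and (21).

*Case $[x]=[y]$.* Let $\Lambda_i$ be a cube of side $\ell=\lceil t^{1/2-\delta}\rceil$ containing $x_i$, where $\delta>0$ is small. The variables $X_t(1_{\Lambda_i})$ lie in $[0,1]$, so (25) gives
$$\ell^{-n}\,\mathbb E\prod_iX_t(1_{\Lambda_i})=\prod_i\Big(\ell^{-d}\sum_{y\in\Lambda_i}p_t(y)\Big)+O(\ell^{-n}t^{-\gamma/2}).$$
Fix $\delta<\min(\gamma/(2n),1/4)$. By (15) and (20), the right side is $\prod_ip_t(x_i)+O(t^{-n/2-\gamma'})$ for some $\gamma'>0$.

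By (7), the left side is the average of $\frac{[y]!}{N!}\mathbb E|\Psi_t([y])|^2$ over $y\in\prod_i\Lambda_i$. We have $[y]!=1$ except for a fraction $O(\ell^{-d})$ of these tuples. By (15), (20) and (21), after decreasing $\gamma'$, the average equals
$$\tfrac1{N!}\mathbb E|\Psi_t([x])|^2+O(t^{-n/2-\gamma'})=\tfrac1{[x]!}\,\mathbb E\prod_i|\psi_t(x_i)|^2+O(t^{-n/2-\gamma'}).$$
This proves (3).

For finitely supported $\psi_0$, convergence in law follows from (3), the lower bound in Theorem 1, and the method of moments. For any $\psi_0\in\ell^2$, splitting time in half and using (13) gives $\mathbb E|\psi_t(x)|^2\le Ct^{-d/2}\|\psi_0\|_2^2$. The general case follows by approximation. ∎

### 4.3 Proof of Theorem 2

Fix a normalized finitely supported $\psi_0$, and $f\in C^1$ with $|f|+|\nabla f|\le C(1+|x|)^q$. Put $Y_t=\sum_xf(x/\sqrt t)|\psi_t(x)|^2$. Cut off at $|x|=\sqrt t\log^2t$ and use (15) and (25):
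$$\mathbb E\Big|Y_t-\sum_xf(x/\sqrt t)p_t(x)\Big|\le Ct^{-\gamma}.$$
Choose $a\ge2$ with $a\gamma>1$. Then (2) holds almost surely along $t_k=k^a$.

*Intermediate times.* Put $s=t_k$, $I=[t_k,t_{k+1}]$, $\ell=\lceil s^{1/2-1/(4a)}\rceil$ and $\Lambda=\{|x|\le\sqrt s\log^2s\}$. Define
$$\varepsilon_k=\sup_{t\in I}\Big(\sum_{x\notin\Lambda}|x|^q|\psi_t(x)|^2+\sum_{x\in\Lambda,\ |y-x|\ge\ell}|U_{t,s}(y,x)|^2\Big).$$
Since $|I|\le Cs^{1-1/a}$, (15) and stationarity show that both sums have negligible expectation for each $t\in I$. The same is true of $\varepsilon_k$. To see this, apply
$$\sup_I|h|^2\le|h(s)|^2+\int_I(|h|^2+|h'|^2)$$
to each entry, and use (1) to bound its derivative by that entry and its neighbours.

Extend $f(\cdot/\sqrt s)$ from $\Lambda$ to a function $g$ on $\mathbb Z^d$ with $\|g\|_\infty+\sqrt s\operatorname{Lip}(g)\le C(\log s)^{2q}$. Then
$$X_t(g)-X_s(g)=\langle\psi_t,[g,U_{t,s}]\psi_s\rangle .$$
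Partition $\mathbb Z^d$ into cubes of side $\ell$, and decompose $[g,U_{t,s}]1_\Lambda$ into the corresponding blocks. A block between equal or touching cubes has norm at most $C\ell\operatorname{Lip}(g)$, as one sees by subtracting a constant from $g$. The sum of all such blocks obeys the same bound, up to a factor $3^d$. The remaining blocks have total Hilbert–Schmidt norm at most $2\|g\|_\infty\sqrt{\varepsilon_k}$.

Also $\|1_{\Lambda^c}\psi_s\|\le\sqrt{\varepsilon_k}$, and $|f(x/\sqrt t)-g(x)|\le Cs^{-1/a}(\log s)^{2q+2}$ on $\Lambda$. Altogether,
$$\sup_{t\in I}|Y_t-Y_s|\le C(\log s)^{2q+2}\big(s^{-1/(4a)}+\sqrt{\varepsilon_k}+\varepsilon_k\big).$$
This tends to zero almost surely and in $L^1$. The $L^1$ statement for $\psi_0=\delta_0$ controls the oscillation of $\sum_xf(x/\sqrt t)p_t(x)$ on $I$. So (2) holds almost surely for this $f$ and $\psi_0$.

*All $f$ and $\psi_0$.* Apply this to a countable dense set of finitely supported unit vectors that contains every $\delta_x$. As test functions take a countable subset of $C_c^1$ that is uniformly dense in $C_c$, and the functions $(1+|x|^2)^j$. The latter give tightness and uniform integrability of all moments. By linearity, these bounds hold for every finitely supported $\psi_0$. Approximation in $f$, and approximation in $\psi_0$ using unitarity, give (2) as stated. The second moment bounds follow from Theorem 1.

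*The sup norm.* By (15) for $N$ particles at one site,
$$\mathbb E\sum_y|U_t(y,x)|^{2N}\le C_Nt^{-(N-1)d/2}.$$
Since $N$ is arbitrary, Borel–Cantelli gives $\|U_t\delta_x\|_\infty\le t^{-d/4+o(1)}$ along the integers. This extends to all $t$, because (1) gives $\|U_{t,s}\|_{\ell^\infty\to\ell^\infty}\le C$ for $|t-s|\le1$. The matching lower bound holds because half of the mass of $|\psi_t|^2$ lies in $\{|x|\le C\sqrt t\}$ for large $t$. ∎

## 5. Ergodic potentials

Now $N=1$. We use the corrector method of stochastic homogenization [PV].

### 5.1 The corrector

Call a kernel $F_{\theta,\omega}(x,y)$ *covariant* if shifting $(\theta,\omega)$ by $z$ has the same effect as shifting $(x,y)$ by $z$. Let $\widehat{\mathcal H}$ be the Hilbert space of covariant kernels with norm
$$\|F\|_\wedge^2=\int\mathbb E\sum_x|F(x,0)|^2d\nu=\int\mathbb E\sum_y|F(0,y)|^2d\nu .$$
The operators $A,W,B$ and the three projections act on $\widehat{\mathcal H}$ by the same formulas as before, and satisfy (S1)–(S3). Here "nonrandom" means independent of $\omega$. So Lemma 6 applies. Write $\widehat{\mathcal E}$ for the energy. By ergodicity, it vanishes only on multiples of the identity.

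Let $\mathcal V$ be the completion of $\operatorname{Dom}B^{1/2}$, modulo these multiples, in the norm $\widehat{\mathcal E}^{1/2}$. By (9), the operator $M$ associated with $\mathcal L^*$ is invertible on $\mathcal V$. By (10) and the Lax–Milgram theorem, $\mathcal L^*:\mathcal V\to\mathcal V'$ is an isomorphism.

For $e\in\mathbb R^d$ define the current and the corrector by
$$J_e(x,y)=i\Delta(x,y)\,e\cdot(y-x),\qquad\chi_e=(\mathcal L^*)^{-1}J_e .$$
Define a symmetric matrix $\mathbf D$ by
$$e\cdot\mathbf De=2\langle J_e,\chi_e\rangle_\wedge. \tag{26}$$
For the potentials $gu_\theta$, neither $\mathcal V$ nor $J_e$ depends on $(g,\lambda)$, and $\mathcal L^*$ is affine in $(g,\lambda)$. Hence $\mathbf D$ is analytic in $(g,\lambda)$.

### 5.2 Proof of (4)

Fix $e$. For large $T$ put $\kappa=T^{-1/2}$, and let $\mathsf e$ be multiplication by $\exp(i\kappa\,e\cdot x)$. For fixed $\theta$ put $F_t=P_tE_{00}$, so that $\Pi F_t=p_t$. By (8), $|\langle F_t,G\rangle|\le\sup_\omega\|G\|_{\rm op}$.

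**Lemma 15.** Let $Y$ be a bounded covariant kernel of finite range. Suppose that
$$|\langle F,Y\rangle_\wedge|^2\le a_1^2\,\widehat{\mathcal E}(F)+a_0^2\,\|\Pi F\|_\wedge^2\quad\text{for all }F\in\operatorname{Dom}B^{1/2}.$$
Then for a.e. $\theta$, with $C$ independent of $Y$,
$$\int_0^T|\langle F_t,\mathsf eY\rangle|\,dt\le C(a_1\sqrt T+a_0T)+O_{\theta,Y}(1).$$

*Proof.* By the Hahn–Banach and Riesz theorems, $\Pi Y=\Pi Ah_1+h_0$. Here $h_j\in\widehat{\mathcal H}_j$, $\|h_j\|_\wedge\le a_j$, and $h_1$ is supported on nearest-neighbour pairs. Also $h_2=(1+B)^{-1/2}QY$ has finite range, and $\|h_2\|_\wedge\le Ca_1$. For fixed $\theta$,
$$\langle F_t,\mathsf eY\rangle=-\langle A(\bar{\mathsf e}p_t),h_1\rangle+\langle p_t,\mathsf eh_0\rangle+\langle(1+B)^{1/2}QF_t,\mathsf eh_2\rangle .$$

Let $1\le s\le T$, and let $m$ be the weight for $\phi=|x|/\sqrt s$. By (14) and (12),
$$\sup_{s\le t\le2s}\|mF_t\|^2+\int_s^{2s}\mathcal E(mF_t)\,dt\le Cs^{-d/2}.$$
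Since $\kappa\le s^{-1/2}$,
$$\|mA(\bar{\mathsf e}p_t)\|^2+\|m(1+B)^{1/2}QF_t\|^2\le C\mathcal E(mF_t)+Cs^{-1}\|mF_t\|^2 .$$
The ergodic theorem gives $\|m^{-1}h_j\|\le Cs^{d/4}\|h_j\|_\wedge$ for $s\ge s_0(\theta,Y)$. By Cauchy–Schwarz, the integral over $[s,2s]$ is then at most $C(a_1\sqrt s+a_0s)$. Sum over dyadic $s$. The initial interval contributes $O_{\theta,Y}(1)$. ∎

Kernels $(1+B)^{-1}Y$, with $Y$ bounded and of finite range, form a core for $B$. So for each $\varepsilon>0$ there is a covariant $\chi$ of finite range, with $\chi$ and $B\chi$ bounded, such that $\widehat{\mathcal E}(\chi-\chi_e)\le\varepsilon^2$.

Taylor expansion gives $\mathsf e^{-1}H\mathsf e=H+\kappa J_e+\kappa^2H'+O(\kappa^3)$, where $H'$ has zero diagonal. For $G=\mathsf e(1+i\kappa\chi)$ it follows that
$$\mathcal L^*G=\mathsf e\big[i\kappa Y_1+\kappa^2\langle J_e,\chi\rangle_\wedge+\kappa^2Y_2+O_\chi(\kappa^3)\big],$$
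with the error in operator norm, where
$$Y_1=\mathcal L^*\chi-J_e,\qquad Y_2=J_e\chi-iH'-\langle J_e,\chi\rangle_\wedge .$$

By (10), Lemma 15 applies to $Y_1$ with $a_1=C\varepsilon$ and $a_0=0$. The diagonal of $Y_2$ has mean zero. By ergodicity, $\Pi Y_2$ therefore lies in the closure of $\Pi A\widehat{\mathcal H}_1$. So the lemma applies to $Y_2$ with $a_0=\varepsilon$ and some finite $a_1$.

Integrate the identity $\frac d{dt}\langle F_t,G\rangle=-\langle F_t,\mathcal L^*G\rangle$, which is justified by (14) and spatial truncation of $G$. For $\varphi(t)=\sum_x\exp(i\kappa\,e\cdot x)p_t(x)$ we obtain, uniformly in $t\le T$,
$$\varphi(t)=1-\frac{e\cdot\mathbf De}{2T}\int_0^t\varphi(s)\,ds+O(\varepsilon)+o_{T\to\infty}(1).$$
Apply Gronwall's inequality and let $\varepsilon\to0$ along a sequence. For a.e. $\theta$ and all rational $e$, we get $\varphi(T)\to\exp(-\frac12e\cdot\mathbf De)$. Replacing $e$ by $-e$ shows that $\mathbf D$ is real.

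By Theorem 1, the rescaled densities are bounded and equicontinuous, with uniformly decaying tails. So they converge uniformly to the density of the limiting Gaussian law. That density is bounded, so $\mathbf D$ is positive definite. ∎

### 5.3 Proof of (5)

All norms here are in $\widehat{\mathcal H}$, and constants are uniform in $0<\lambda\le1$. Put $\eta=\lambda^2$. Let $\mathcal G=\overline{A\widehat{\mathcal H}_0}\subset\widehat{\mathcal H}_1$, and let $S$ project onto $\widehat{\mathcal H}_1\ominus\mathcal G$. Stationary gradients have mean zero, so $SJ_e=J_e$.

Write $\chi_e=(h,o,r)$, where $h\in\mathcal G$ stands for the component $Af$. Put $L_2=\Pi_2\mathcal L^*\Pi_2$, whose inverse on $\widehat{\mathcal H}_2$ is uniformly bounded by (S2). The equation $\mathcal L^*\chi_e=J_e$ reads
$$\Pi Ao=0,\qquad-h-\Pi_1Ao-\Pi_1Wr=J_e,\qquad L_2r=Wo .$$
Hence $o=So$ and
$$S(\eta\Gamma-A)S\,o=J_e,\qquad\Gamma=\lambda^{-2}\,\Pi_1W^*L_2^{-1}W\Pi_1 .$$

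Clearly $\|\Gamma\|\le C$. For $y\in\widehat{\mathcal H}_1$ and $r'=\lambda^{-1}L_2^{-1}Wy$, (S3) gives
$$\operatorname{Re}\langle y,\Gamma y\rangle=\|B^{1/2}r'\|^2\ge c\|B^{-1/2}L_2r'\|^2\ge c\|y\|^2 .$$
By (26), $e\cdot\mathbf De=2\eta\operatorname{Re}\langle o,\Gamma o\rangle\asymp\eta\|o\|^2$.

Let $o'=So'$ solve $S(\eta-A)So'=J_e$. On the range of $S$, the operators $S(\eta-A)S$ and $S(\eta\Gamma-A)S$ differ by $O(\eta)$, and both have inverses of norm $O(1/\eta)$. The resolvent identity gives $\|o\|\asymp\|o'\|$. It remains to show that $\sigma_e(\eta)=2\|o'\|^2$.

Let $Y$ be multiplication by $e\cdot x+f(T_x\theta)$. Then
$$\int\sum_x|e^{-itH}(x,0)|^2|Y(x)-Y(0)|^2d\nu=\|e^{itH}Ye^{-itH}-Y\|^2=\Big\|\int_0^te^{sA}(J_e+Af)\,ds\Big\|^2 .$$
The Abel mean of $(2-2\cos Et)/E^2$ is $2/(\eta^2+E^2)$. By the spectral theorem,
$$\sigma_e(\eta)=2\min_{h\in\mathcal G}\|(\eta-A)^{-1}(J_e+h)\|^2. \tag{27}$$

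Since $\Pi Ao'=0$, we have $(\eta-A)o'=J_e+h'$ for some $h'\in\mathcal G$. For $f\in\widehat{\mathcal H}_0$,
$$\langle o',(\eta-A)^{-1}Af\rangle=\eta\,\langle(\eta^2-A^2)^{-1}(J_e+h'),f\rangle .$$
The kernel $J_e+h'$ is antisymmetric under transposition, and $A^2$ commutes with transposition because $H$ is real. So the first argument on the right has zero diagonal, and the inner product vanishes. Thus $h'$ is the minimizer in (27). This completes the proof of Theorem 4. ∎

### 5.4 Proof of Corollary 5

Part 1 follows from Theorems 1, 2 and 4.

For part 2, we have $J_e\perp\mathcal G$ and $\|J_e\|_\wedge^2=2|e|^2$. So (27) gives $\sigma_e(\eta)\ge c|e|^2$ for $\eta\le1$. Let $e_j$ be the coordinate vectors and let $\Pi_A$ project onto $\ker A$. Since $\mathcal G\perp\ker A$,
$$2\eta^{-2}\sum_j\|\Pi_AJ_{e_j}\|_\wedge^2\le\sum_j\sigma_{e_j}(\eta)\le\mathsf m(\eta)=2\sum_j\|(\eta-A)^{-1}J_{e_j}\|_\wedge^2\le4d\,\eta^{-2}.$$
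Moreover $\eta^2\mathsf m(\eta)\to2\sum_j\|\Pi_AJ_{e_j}\|_\wedge^2$ as $\eta\to0$. Now apply (5).

For part 3, we first extend (4) to every $\theta$. For two potentials $u,u'$, the map $[u-u',\cdot\,]$ equals $Q[u-u',Q\,\cdot\,]$. Duhamel's formula and the integral bound in (11) therefore give
$$\sup_t\|P_t^u-P_t^{u'}\|\le C\|u-u'\|_\infty .$$
Average both kernels over pairs of intervals of length $\delta\sqrt t$, and use (20):
$$\sqrt t\,|p_t^u(x)-p_t^{u'}(x)|\le C\delta^\beta+C\delta^{-1}\|u-u'\|_\infty\qquad(t\ge\delta^{-2}).$$
In this step $\lambda$ is fixed and $C$ may depend on it. The map $\theta\mapsto u_\theta$ is continuous in $\ell^\infty$, and (4) holds on a dense set of phases. Hence it holds for all phases.

If $|g|>1$ and $\alpha$ is Diophantine, Jitomirskaya and Krüger [JK, Corollary 1.2] proved
$$\int_0^1\sup_t|e^{-itH_\theta}(x,0)|\,d\theta\le Ce^{-c|x|}.$$
So $\mathsf m$ is bounded.

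If $|g|<1$, the spectral measures are absolutely continuous [A]. On $\ell^2(\mathbb Z)$, this implies by the Guarneri–Combes–Last bound [L] that
$$\liminf_{T\to\infty}T^{-3}\int_0^T\sum_xx^2|e^{-itH_\theta}(x,0)|^2dt>0 .$$
Fatou's lemma gives $\liminf_{\eta\to0}\eta^2\mathsf m(\eta)>0$. In both cases part 2 applies. ∎

**Remark (non-ergodic potentials).** Formula (4) persists, with the same $\mathbf D$, if a potential $w$ with $w(x)\to0$ at infinity is added to $u_\theta$. In Section 5.2 this adds $-i[w,\chi]$ to $Y_1$. That kernel has zero diagonal, finite range, and entries tending to zero. The proof of Lemma 15 shows that it contributes only $o(\sqrt T)$.

Thus every decaying potential has the same diffusion constant as $u=0$, which is of order $\lambda^{-2}$. Yet suitable slowly decaying random potentials on $\mathbb Z$ almost surely satisfy $\sup_t\sum_xx^2|e^{-itH}(x,0)|^2<\infty$ [Si]. So bounded position moments of a single non-ergodic operator do not imply $D=O(\lambda^2)$.
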